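# An Exponential Advantage of Entanglement in Zero-Error Communication

Claude

*Autonomous unpublished manuscript*

**Abstract**

The *zero-error capacity* of a noisy classical channel is the best rate at which it carries information with no possibility of a mistake. Leung, Mančinska, Matthews, Ozols and Roy (Comm. Math. Phys., 2012) discovered that shared entanglement can raise this rate. In all earlier examples known to us, the gain is at most a constant factor.

We prove that the gain can be exponential. For every $k$ we give an explicit channel whose zero-error capacity is exactly $\log_2 k$ bits, while a single use of it, assisted by a finite-dimensional entangled state, transmits at least $k/32-2$ bits without error. The channels are built from the universal graphs for minrank, whose Lovász $\vartheta$-function was determined by Chlamtáč and Haviv.

The main ingredient is an $n\times n$ magic square whose rows and columns are constrained by a code of dimension $O(\log n)$. We show that it has a finite-dimensional quantum solution for *every* pattern of signs, by letting the associated group act on a nonpositively curved square complex.

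## 1 Introduction

In the *zero-error coding* problem, a sender must convey a message through a noisy channel so that the receiver recovers it with certainty. The channel is described by its *confusability graph* $G$. The vertices are the inputs, and two inputs are adjacent if they can lead to the same output. One use of the channel distinguishes $\alpha(G)$ messages, where $\alpha$ is the independence number, and $t$ uses distinguish $\alpha(G^t)$ messages, where $G^t$ is the $t$th strong power. For example, the 5-cycle allows two messages in one use and five in two uses. The *Shannon capacity* [25] is $c(G)=\sup_t\alpha(G^t)^{1/t}$, so the optimal rate is $\log_2 c(G)$ bits per use.

Cubitt, Leung, Matthews and Winter [10] considered the same task for parties that share an entangled state. We write $\alpha^*(G)$ and $c^*(G)$ for the resulting analogues of $\alpha(G)$ and $c(G)$. They showed that $\alpha^*$ can exceed $\alpha$, and Leung et al. [16] showed that the advantage can persist over many uses. Their example is a symplectic graph with $c(G)=7$ and $c^*(G)=9$.

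The separation rests on a difference between two upper bounds on $c(G)$. The $\vartheta$-function of Lovász [18] remains valid in the presence of entanglement [2, 11], whereas the minrank bound of Haemers [13] over a finite field does not. Thus the following inequalities hold.

**Theorem 1.1** ([18, 13, 2, 11]). *For every graph $G$,*
$$c(G)\le c^*(G)\le\vartheta(G)\qquad\text{and}\qquad c(G)\le \mathrm{minrk}_2(G).$$

Infinite families with $c^*(G)\ge c(G)^{1+\delta}$, for a constant $\delta>0$, were given in [5, 6]. To our knowledge, it has remained open whether the ratio $\log c^*(G)/\log c(G)$ of the two rates is bounded. Recent work has concentrated on upper bounds for $c^*$ [17, 21]. In particular, Li [17] proved that $c^*$ can be smaller than $\vartheta$, so a large $\vartheta$-function does not by itself provide a code. We show that the ratio is unbounded, and that one rate can be exponential in the other.

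Two lines of work lead to our construction.

**Universal Graphs for Minrank.** Peeters [22] introduced a graph $G_k$ such that $\mathrm{minrk}_2(G)\le k$ exactly when $\overline G$ has a homomorphism to $G_k$. Chlamtáč and Haviv [8] used it to compare minrank with a semidefinite program that is not a relaxation of minrank. They solved the program on $G_k$ and transported the solution along homomorphisms. Their computation gives
$$c(\overline{G_k})=k,\qquad \vartheta(\overline{G_k})=2^{k/2}+1-2^{1-k/2}. \tag{1}$$
Thus $G_k$ has no clique of size $k+1$, yet to real vectors it looks like an exponentially large clique. We prove a similar statement with projective measurements in place of vectors. We map a very large clique into the universal graph by a *quantum homomorphism*, in the sense of [19].

**Magic Squares.** Mermin [20] and Peres [23] gave parity constraints on the rows and columns of a $3\times3$ array that can be satisfied by matrices but not by bits. Cleve, Liu and Slofstra [9] associate with every such linear system a *solution group* with a central element $J$. The system has a solution in operators exactly when $J\ne1$. Slofstra and Zhang [26] used small cancellation theory to establish this for certain systems defined by graphs. Such solutions may be infinite-dimensional. To obtain matrices, one needs $J$ to survive in a finite quotient.

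### 1.1 Our Contribution

#### 1.1.1 Codes Assisted by Entanglement

Our main result is the following.

**Theorem 1.2.** *For every positive integer $k$ there is an explicit graph $G$ such that*
$$c(G)=k\qquad\text{and}\qquad c^*(G)\ge\alpha^*(G)\ge 2^{k/32-2}.$$

The graphs in Theorem 1.2 are versions of $\overline{G_k}$ with matrices in place of vectors. For $\overline{G_k}$ itself we obtain a weaker bound, which still separates the two rates exponentially.

**Theorem 1.3.** *For every positive integer $k$,*
$$2^{\sqrt{k/8}-2}\le\alpha^*(\overline{G_k})\le c^*(\overline{G_k})\le 2^{k/2}+1 .$$

The last inequality follows from (1) and Theorem 1.1. Our contribution is the first.

#### 1.1.2 Rank versus Quantum Measurements

Fix vectors $w_1,\dots,w_n$ of length $\ell$. If an $n\times n$ matrix $M$ satisfies
$$M_{ij}=\langle a_i,w_j\rangle+\langle w_i,b_j\rangle$$
for some vectors $a_i$ and $b_j$, then its rank is at most $2\ell$. We prove that this restriction disappears when $a_i$ and $b_j$ are outcomes of measurements. Below, $R_i^a$ denotes the projection associated with the outcome $a$ of the measurement $R_i$.

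**Theorem 1.4.** *Let $m\ge1$, $n=2^m$ and $\ell=2m+1$. There are vectors $w_1,\dots,w_n\in\mathbb F_2^\ell$ with the following property. For every finite field $\mathbb F$ of characteristic two and every $M\in\mathbb F^{n\times n}$, there are projective measurements $R_1,\dots,R_n,C_1,\dots,C_n$ on a common finite-dimensional space, with outcomes in $\mathbb F^\ell$, such that*
$$R_i^aC_j^b\neq0\quad\Longrightarrow\quad\langle a,w_j\rangle+\langle w_i,b\rangle=M_{ij}.$$

We take the $w_i$ from the parity-check matrix of an extended BCH code. The absence of relations among three of them makes the solution group act on a CAT(0) square complex. The absence of relations among four of them prevents the Euclidean planes in that complex from branching. A theorem of Reyes [24], which extends Agol's theorem [1], then supplies the required finite quotient. Our proof gives no explicit bound on the dimension.

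### 1.2 Outline

Section 2 collects the definitions and states the three results from geometric group theory that we use. Section 3 constructs the groups and proves Theorem 1.4. Section 4 turns that theorem into codes and proves Theorems 1.3 and 1.2. Section 5 describes what remains open.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and $\langle x,y\rangle=\sum_s x_sy_s$ over any field. Two distinct vertices of the strong power $G^t$ are adjacent if they are equal or adjacent in every coordinate.

### 2.1 Entanglement-Assisted Capacity

We use the standard algebraic description of the protocols of [10] (see [2, 6]).

**Definition 2.1.** *For a graph $G=(V,E)$, let $\alpha^*(G)$ be the largest $n$ for which there are positive semidefinite matrices $\rho$ and $\rho_i^v$, for $i\in[n]$ and $v\in V$, such that $\operatorname{tr}\rho=1$ and*

1. *$\sum_{v}\rho_i^v=\rho$ for every $i$;*
2. *$\rho_i^u\rho_j^v=0$ whenever $i\ne j$ and $u,v$ are equal or adjacent.*

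*Put $c^*(G)=\sup_t\alpha^*(G^t)^{1/t}$.*

To send the message $i$, the sender measures her part of the shared state and feeds the outcome $v$ to the channel. The receiver's part is then proportional to $\rho_i^v$. The second condition allows him to identify $i$ once he has seen the channel output.

A *measurement* is a finite family $P=\{P^v\}$ of orthogonal projections on $\mathbb R^D$, where $D\ge1$, that sum to the identity. Outcomes with $P^v=0$ may be discarded. For two measurements $P$ and $Q$ on the same space, call their outcomes $u$ and $v$ *compatible* if $P^uQ^v\ne0$. By transposition, this is equivalent to $Q^vP^u\ne0$.

We use two operations on measurements.

- In a *tensor product*, the outcomes are tuples. Two tuples are compatible exactly when they are compatible in every coordinate.
- In a *relabeling*, we apply a function to the outcome and add the projections that receive the same label. Compatible labels always come from some pair of compatible outcomes.

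**Lemma 2.2** (cf. [19]). *Let $H$ be a graph, and let $P_1,\dots,P_n$ be measurements on a common space with outcomes in $V(H)$. Suppose that for all $i\ne j$, compatible outcomes of $P_i$ and $P_j$ are adjacent in $H$. Then $\alpha^*(\overline H)\ge n$.*

**Proof:** Take $\rho=I/D$ and $\rho_i^v=P_i^v/D$. Vertices that are equal or adjacent in $\overline H$ are not adjacent in $H$, so both conditions of Definition 2.1 hold. ∎

### 2.2 The Universal Graphs

**Definition 2.3.** *For a finite field $\mathbb F$ and positive integers $k,d$, the vertices of $G_{k,d}(\mathbb F)$ are the pairs $(A,B)$ of $d\times kd$ matrices over $\mathbb F$ with $AB^{\mathsf T}=I_d$. Two vertices $(A,B)$ and $(A',B')$ are adjacent if $AB'^{\mathsf T}=A'B^{\mathsf T}=0$.*

The graph $G_k$ of [22, 8] is $G_{k,1}(\mathbb F_2)$. The next lemma is an instance of the fractional Haemers bound [3, 7].

**Lemma 2.4.** *The complement of $G_{k,d}(\mathbb F)$ has Shannon capacity $k$.*

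**Proof:** Call this complement $G$. For $s\in[k]$, let $E_s$ consist of $k$ blocks of size $d\times d$, with $I_d$ in position $s$ and zeros elsewhere. The vertices $(E_s,E_s)$ are independent in $G$, so $c(G)\ge k$.

Now consider an independent set of size $N$ in $G^t$. To its member $z=((A_1,B_1),\dots,(A_t,B_t))$ assign
$$A_z=A_1\otimes\dots\otimes A_t,\qquad B_z=B_1\otimes\dots\otimes B_t.$$
Then $A_zB_z^{\mathsf T}=I_{d^t}$. Distinct members $z,z'$ are adjacent in $G_{k,d}(\mathbb F)$ in some coordinate, so $A_zB_{z'}^{\mathsf T}=0$. Stacking these matrices factors the identity of order $Nd^t$ through a space of dimension $(kd)^t$. Hence $N\le k^t$. ∎

### 2.3 Groups Acting on Square Complexes

We refer to [4] for background. A *CAT(0) space* is a geodesic metric space whose triangles are at least as thin as Euclidean ones. In particular, geodesics in it are unique. A *square complex* is made of Euclidean unit squares. The *link* of a vertex is the graph with a vertex for each incident edge and an edge for each incident corner of a two-dimensional cell.

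A group acts *geometrically* on a locally finite complex if it acts by automorphisms, with finite cell stabilizers and finitely many orbits of cells. The action need not be faithful.

**Definition 2.5.** *Let $K$ be a finite two-dimensional simplicial complex made of Euclidean triangles. A* simple complex of finite groups *over $K$ assigns a finite group $\Gamma_\sigma$ to each simplex $\sigma$, and an injective homomorphism $\Gamma_\sigma\to\Gamma_\tau$ to each inclusion $\tau\subset\sigma$, consistently with composition.*

*The* local link *at a vertex $y$ is the following graph. For each edge $e\ni y$ it has a vertex for every coset in $\Gamma_y/\Gamma_e$. For each triangle $f\ni y$ it has an edge for every coset $g\Gamma_f\in\Gamma_y/\Gamma_f$. This edge joins $g\Gamma_e$ to $g\Gamma_{e'}$, where $e,e'$ are the sides of $f$ at $y$, and its length is the angle of $f$ at $y$.*

The first result we need is the developability theorem, which originates in work of Gersten and Stallings.

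**Theorem 2.6** ([4, Theorem II.12.28], with the link condition of [4, Chapter II.5]). *Suppose that $K$ is simply connected and that every cycle in every local link has length at least $2\pi$. Then there is a group $\Gamma$ generated by isomorphic copies of the groups $\Gamma_\sigma$, in which the given injections are inclusions. It acts on a CAT(0) complex $\widetilde K\supseteq K$ so that*

1. *every orbit of points meets $K$ exactly once;*
2. *the stabilizer of a simplex $\sigma$ of $K$ is $\Gamma_\sigma$;*
3. *the link in $\widetilde K$ of a vertex of $K$ is its local link.*

A *flat* is an isometrically embedded Euclidean plane. A *triplane* is the space obtained by gluing three Euclidean half-planes along their boundary lines. The next statement combines Wise's Flat Triplane Theorem, proved in [14], with the characterization of isolated flats by Hruska and Kleiner [15].

**Theorem 2.7** ([14, 15]). *Let $\Gamma$ act geometrically on a CAT(0) square complex that contains no isometrically embedded triplane. Then the complex has isolated flats, and $\Gamma$ is hyperbolic relative to a finite, possibly empty, collection of virtually abelian subgroups.*

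**Theorem 2.8** ([24]). *Let $\Gamma$ act geometrically on a CAT(0) cube complex, and suppose that $\Gamma$ is hyperbolic relative to virtually abelian subgroups. Then $\Gamma$ is virtually special. In particular, it has a torsion-free subgroup of finite index.*

We use these two theorems only through the following consequence.

**Corollary 2.9.** *Let $\Gamma$ act geometrically on a CAT(0) square complex in which no two distinct flats share a half-plane. Then every element of order two in $\Gamma$ has a nontrivial image in some finite quotient.*

**Proof:** A triplane contains two distinct flats that share a half-plane, so the complex contains no triplane. By Theorems 2.7 and 2.8, $\Gamma$ has a torsion-free subgroup of finite index. The intersection of its conjugates is a normal subgroup of finite index with no element of order two. ∎

## 3 The Group Family $\Gamma_M$

Here we associate a group $\Gamma_M$ with each binary matrix $M$, verify the hypothesis of Corollary 2.9 for it, and deduce Theorem 1.4.

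Let $n=2^m$, $\ell=2m+1$ and $W=\mathbb F_2^\ell$. List the elements of $\mathbb F_{2^m}$ as $z_1,\dots,z_n$, and set
$$w_i=(1,z_i,z_i^3)\in\mathbb F_2\times\mathbb F_{2^m}\times\mathbb F_{2^m}\cong W.$$
Let $\Lambda$ be the Cayley graph on $W$ in which $x$ is adjacent to $x+w_i$ for every $i$.

**Claim 3.1.** *The graph $\Lambda$ is simple and triangle-free, and every path with two edges lies in exactly one 4-cycle.*

**Proof:** The $w_i$ are distinct, and their first coordinate shows that no odd number of them sum to zero. Thus $\Lambda$ is simple and triangle-free.

Suppose that $w_i+w_j=w_{i'}+w_{j'}$ with $i\ne j$. Put $s=z_i+z_j=z_{i'}+z_{j'}$, which is nonzero. The identity $z_i^3+z_j^3=s^3+sz_iz_j$ gives $z_iz_j=z_{i'}z_{j'}$. The two pairs have the same sum and product, so $\{i,j\}=\{i',j'\}$. Therefore the only common neighbors of $x$ and $x+w_i+w_j$ are $x+w_i$ and $x+w_j$. ∎

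### 3.1 The Action of $\Gamma_M$ on a Square Complex

**Lemma 3.2.** *For every $M\in\mathbb F_2^{n\times n}$ there are a group $\Gamma_M$, a central element $J$ of order two, and homomorphisms $r_i,s_j:W\to\Gamma_M$, for $i,j\in[n]$, such that*
$$r_i(w_j)=J^{M_{ij}}s_j(w_i)\qquad\text{for all } i,j. \tag{2}$$
*Moreover, $\Gamma_M$ acts geometrically on a CAT(0) square complex in which every edge has an endpoint whose link is isomorphic to $\Lambda$.*

**Proof:** Start with the complete bipartite graph with sides $p_1,\dots,p_n$ and $q_1,\dots,q_n$. Subdivide the edge $p_iq_j$ by a vertex $e_{ij}$, and let $K$ be the cone over the resulting graph, with apex $o$. The triangles of $K$ are $\{o,e_{ij},p_i\}$ and $\{o,e_{ij},q_j\}$. Make each of them an isosceles right triangle with hypotenuse $1$ and with the right angle at $e_{ij}$. Being a cone, $K$ is simply connected.

Let $Z=\{1,J\}$ be a group of order two. Assign

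- the group $Z$ to every simplex that contains $o$;
- the group $Z\times\mathbb F_2$ to the vertex $e_{ij}$ and to the edges $e_{ij}p_i$ and $e_{ij}q_j$;
- the group $Z\times W$ to each of the vertices $p_i$ and $q_j$.

Every injection is the identity on $Z$. The groups of the edges $e_{ij}p_i$ and $e_{ij}q_j$ map identically to the group of $e_{ij}$. Their maps to the groups of $p_i$ and $q_j$ are, respectively,
$$(\zeta,\varepsilon)\mapsto(\zeta,\varepsilon w_j)\qquad\text{and}\qquad(\zeta,\varepsilon)\mapsto(\zeta J^{\varepsilon M_{ij}},\varepsilon w_i). \tag{3}$$
These are injective homomorphisms. Every triangle carries the group $Z$, so the maps are consistent with composition.

The images in (3) are $Z\times\{0,w_j\}$ and $Z\times\{0,w_i\}$, whatever the value of $M_{ij}$. Hence the local links do not depend on $M$. They are as follows.

- At $o$, the link is the complete bipartite graph with every edge subdivided once. Each cycle has at least eight edges, of length $\pi/4$ each.
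- At $e_{ij}$, the link is a cycle with four edges, of length $\pi/2$ each.
- At $p_i$, the edge $p_io$ contributes a vertex for each $x\in W$, and the edge $p_ie_{ij}$ contributes a vertex for each pair $\{x,x+w_j\}$. Each pair is joined to its two elements. The link is therefore $\Lambda$ with every edge subdivided once. By Claim 3.1, each cycle has at least eight edges, of length $\pi/4$ each. The same holds at $q_j$.

Theorem 2.6 provides a group $\Gamma_M$ acting on a CAT(0) complex $\widetilde K$. Let $r_i$ and $s_j$ be the inclusions of the factors $W$ at $p_i$ and $q_j$. The element $J$ has order two. It is central because it belongs to each of the abelian groups that generate $\Gamma_M$. Equation (2) follows from (3).

Every triangle of $\widetilde K$ contains exactly one translate of a vertex $e_{ij}$, and the four triangles around such a vertex form a unit square. Merging them turns $\widetilde K$ into a square complex with the same metric. Its edges are the translates of the edges $op_i$ and $oq_j$, and the link of every translate of $p_i$ or $q_j$ is now $\Lambda$. The complex is locally finite, the stabilizers are finite, and $K$ is finite. Thus the action is geometric. ∎

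### 3.2 The Flats of the Complex

**Lemma 3.3.** *In the square complex of Lemma 3.2, no two distinct flats share a half-plane.*

**Proof:** A flat $\Pi$ is closed and convex. We first check that it is a subcomplex. Its intersection with the interior of a square is closed in that interior, and it is also open there, by invariance of domain. So $\Pi$ contains every square whose interior it meets. The 1-skeleton contains no open disc of $\Pi$, so these squares are dense in $\Pi$, and by local finiteness they cover it. They meet edge to edge, and hence form the standard square grid.

Suppose that distinct flats $\Pi$ and $\Pi'$ share a half-plane. Then $\Pi\cap\Pi'$ is a proper closed convex subset of $\Pi$ containing a half-plane, so it is itself a half-plane. Since it is a subcomplex, its boundary is a line of the grid.

By Lemma 3.2, this line contains a vertex $v$ whose link is $\Lambda$. The four squares of $\Pi$ at $v$ give a 4-cycle in this link, and so do the four squares of $\Pi'$. Exactly two consecutive squares are common to both flats. We have thus found two different 4-cycles of $\Lambda$ through one path with two edges, contrary to Claim 3.1. ∎

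### 3.3 Proof of Theorem 1.4

First let $\mathbb F=\mathbb F_2$. By Lemmas 3.2 and 3.3 and Corollary 2.9, the group $\Gamma_M$ has a finite quotient in which $J$ is nontrivial. In the real regular representation of this quotient, the $(-1)$-eigenspace of $J$ is nonzero. It is invariant because $J$ is central. Restricting to it gives a finite-dimensional orthogonal representation $\pi$ of $\Gamma_M$ with $\pi(J)=-I$.

For $a,b\in W$ define
$$R_i^a=\frac1{|W|}\sum_{w\in W}(-1)^{\langle a,w\rangle}\pi(r_i(w)),\qquad C_j^b=\frac1{|W|}\sum_{w\in W}(-1)^{\langle w,b\rangle}\pi(s_j(w)).$$
The matrix $R_i^a$ is the orthogonal projection onto the subspace where each $\pi(r_i(w))$ acts as the scalar $(-1)^{\langle a,w\rangle}$. The analogous statement holds for $C_j^b$. Hence $R_i$ and $C_j$ are measurements. By (2),
$$(-1)^{\langle a,w_j\rangle}R_i^aC_j^b=R_i^a\,\pi(r_i(w_j))\,C_j^b=(-1)^{M_{ij}}R_i^a\,\pi(s_j(w_i))\,C_j^b=(-1)^{M_{ij}+\langle w_i,b\rangle}R_i^aC_j^b .$$
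If $R_i^aC_j^b\ne0$, the signs at the two ends agree. This is the required equation.

For general $\mathbb F$, choose a basis $\theta_1,\dots,\theta_h$ over $\mathbb F_2$, and write $M=\sum_t\theta_tM^{(t)}$ with binary matrices $M^{(t)}$. Let $R_i$ be the tensor product of the $i$th row measurements for $M^{(1)},\dots,M^{(h)}$, with the outcome $(a^{(1)},\dots,a^{(h)})$ relabeled as $\sum_t\theta_ta^{(t)}$. Define $C_j$ in the same way. All factors use the same vectors $w_i$, so compatible outcomes satisfy
$$\langle a,w_j\rangle+\langle w_i,b\rangle=\sum_t\theta_t\bigl(\langle a^{(t)},w_j\rangle+\langle w_i,b^{(t)}\rangle\bigr)=\sum_t\theta_tM^{(t)}_{ij}=M_{ij}.$$
∎

## 4 Codes for Zero-Error Communication

Throughout this section, $n=2^m$ and $\mathbb F$ is a finite field of characteristic two. We identify the set $[n]$ of messages with $\mathbb F_2^m$.

### 4.1 Quantum Factorizations

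**Definition 4.1.** *A* quantum factorization of length $k$ *of a matrix $M\in\mathbb F^{n\times n}$ consists of measurements $P_1,\dots,P_n$ on a common space, with outcomes in $\mathbb F^k\times\mathbb F^k$, that satisfy the following for all $i,j$, including $i=j$. If $(x,y)$ and $(x',y')$ are compatible outcomes of $P_i$ and $P_j$, then $\langle x,y'\rangle=M_{ij}$.*

A matrix of rank at most $k$ has such a factorization on a one-dimensional space. Given factorizations of two matrices, we may tensor the measurements and concatenate the vectors. This gives a factorization of the sum, whose length is the sum of the lengths.

Theorem 1.4 does not directly give a quantum factorization, because $R_i$ and $C_i$ need not be jointly measurable. It does so when every index needs only one of the two.

**Lemma 4.2.** *Let $S\subseteq[n]$, and suppose that $M_{ij}=0$ unless $i\in S$ and $j\notin S$. Then $M$ has a quantum factorization of length $4m+2$.*

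**Proof:** Apply Theorem 1.4 to $M$. For $i\in S$, let $P_i$ be $R_i$, with the outcome $a$ relabeled as $x=(a,w_i)$ and $y=0$. For $j\notin S$, let $P_j$ be $C_j$, with the outcome $b$ relabeled as $x=0$ and $y=(w_j,b)$.

Let $(x,y)$ and $(x',y')$ be compatible outcomes of $P_i$ and $P_j$. If $i\in S$ and $j\notin S$, then $\langle x,y'\rangle=\langle a,w_j\rangle+\langle w_i,b\rangle=M_{ij}$. In every other case $M_{ij}=0$, and one of $x,y'$ is zero. ∎

### 4.2 A Code for the Universal Graph of Minrank $k$

**Theorem 4.3.** *Every matrix $M\in\mathbb F^{n\times n}$ has a quantum factorization of length $8m^2+4m+1$.*

**Proof:** Subtract from $M$ the matrix whose $(i,j)$ entry is $M_{ii}$, which has rank at most one. The difference has zero diagonal. Classify its off-diagonal positions $(i,j)$ by the first coordinate $t$ in which $i$ and $j$ differ, and by the bit $i_t$. This writes the difference as a sum of $2m$ matrices. Each satisfies the hypothesis of Lemma 4.2, for a set of the form $\{i: i_t=\varepsilon\}$. The total length is $1+2m(4m+2)$. ∎

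**Proof of Theorem 1.3:** Only the first inequality needs proof, and it is trivial for $k<32$. For $k\ge32$, let $m=\lfloor\sqrt{k/8}\rfloor-1$. Then $m\ge1$ and $8m^2+4m+1\le k$. By Theorem 4.3, after padding with zeros, the identity matrix over $\mathbb F_2$ has a quantum factorization of length $k$.

An outcome $(x,y)$ with a nonzero projection is compatible with itself. Hence $\langle x,y\rangle=1$, and the outcome is a vertex of $G_k$. For $i\ne j$, compatible outcomes of $P_i$ and $P_j$ satisfy $\langle x,y'\rangle=\langle x',y\rangle=0$, so they are adjacent in $G_k$. Lemma 2.2 gives $\alpha^*(\overline{G_k})\ge2^m\ge2^{\sqrt{k/8}-2}$. ∎

**Remark 4.4.** The same lower bound holds for the symplectic graphs studied in [16]. These have Shannon capacity $2k+1$. Their vertices are the nonzero pairs $(x,y)\in\mathbb F_2^k\times\mathbb F_2^k$, and two distinct vertices are adjacent when $\langle x,y'\rangle+\langle x',y\rangle=0$. Apply Theorem 4.3 to the matrix with ones strictly above the diagonal and zeros elsewhere. Compatible outcomes of distinct measurements then have symplectic product one. Every outcome with a nonzero projection is compatible with some outcome of each other measurement, so the zero pair does not occur, and Lemma 2.2 applies.

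### 4.3 An Improved Code

The length in Theorem 4.3 contains two factors of $m$. One comes from the vectors $w_i$, and the other from the number of applications of Lemma 4.2. We remove the second by letting $8d$ applications jointly produce a block of order $d$. For this we use an interpolation identity familiar from packed secret sharing [12].

**Lemma 4.5.** *Let $T$ and $d$ be positive integers with $T+d\le|\mathbb F|$. There are column vectors $v_1,\dots,v_T\in\mathbb F^d$ such that, for every $U\subseteq[T]$ with $|U|\ge2d-1$, some coefficients $\lambda^U_t\in\mathbb F$ satisfy*
$$\sum_{t\in U}\lambda_t^U\,v_tv_t^{\mathsf T}=I_d .$$

**Proof:** Choose distinct elements $\xi_1,\dots,\xi_T,\eta_1,\dots,\eta_d$ of $\mathbb F$. Let $L_1,\dots,L_d$ be the polynomials of degree less than $d$ with $L_a(\eta_b)=\delta_{ab}$, and put $v_t=(L_1(\xi_t),\dots,L_d(\xi_t))^{\mathsf T}$.

A polynomial $f$ of degree at most $2d-2$ is determined linearly by its values at the points $\xi_t$ with $t\in U$. Hence there are coefficients such that
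$$\sum_{t\in U}\lambda^U_tf(\xi_t)=\sum_{s=1}^df(\eta_s)$$
for all such $f$. Taking $f=L_aL_b$ gives the $(a,b)$ entry of the claimed identity. ∎

Assume that $m\ge2$, and set
$$d=2^{m-2},\qquad T=8d=2^{m+1},\qquad \mathbb F=\mathbb F_{2^{m+2}}.$$
These parameters satisfy the hypothesis of Lemma 4.5. Let $\varphi_1,\dots,\varphi_T$ be all the affine functions from $\mathbb F_2^m$ to $\mathbb F_2$. For distinct messages $i$ and $j$, the set
$$U(i,j)=\{t:\varphi_t(i)=1,\ \varphi_t(j)=0\}$$
has exactly $T/4=2d$ elements.

Define matrices $M^{(1)},\dots,M^{(T)}\in\mathbb F^{n\times n}$ by putting $M^{(t)}_{ij}=\lambda_t^{U(i,j)}$ if $i\ne j$ and $t\in U(i,j)$, and $M^{(t)}_{ij}=0$ otherwise. Since the characteristic is two, Lemma 4.5 gives
$$I_d+\sum_{t=1}^TM^{(t)}_{ij}\,v_tv_t^{\mathsf T}=\delta_{ij}I_d\qquad\text{for all }i,j. \tag{4}$$
Each $M^{(t)}$ satisfies the hypothesis of Lemma 4.2 with $S=\varphi_t^{-1}(1)$. Let $P_1^{(t)},\dots,P_n^{(t)}$ be its quantum factorization of length $4m+2$. Figure 1 describes the encoder.

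> **Block-Encode**$(i)$
>
> Input: A message $i\in[n]$.
>
> - Perform the measurement $P_i^{(1)}\otimes\dots\otimes P_i^{(T)}$, obtaining pairs of column vectors $(x_1,y_1),\dots,(x_T,y_T)$.
> - Output the pair of matrices
> $$A=\bigl[\,I_d\mid v_1x_1^{\mathsf T}\mid\dots\mid v_Tx_T^{\mathsf T}\,\bigr],\qquad B=\bigl[\,I_d\mid v_1y_1^{\mathsf T}\mid\dots\mid v_Ty_T^{\mathsf T}\,\bigr].$$

Figure 1: The encoder **Block-Encode**

**Proof of Theorem 1.2:** For $k\le80$ the edgeless graph on $k$ vertices suffices, since then $k\ge2^{k/32-2}$. For $k\ge81$, let $m=\lfloor(k-17)/32\rfloor$. Then $m\ge2$ and $m\ge k/32-2$. Take $d$ and $\mathbb F$ as above, and let $G$ be the complement of $G_{k,d}(\mathbb F)$. By Lemma 2.4, $c(G)=k$.

For each $i$, Block-Encode$(i)$ is a relabeled tensor product of measurements, and so is itself a measurement. Its output matrices have $d$ rows and
$$d+T(4m+2)=(32m+17)d\le kd$$
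columns. Pad them with zeros to $kd$ columns.

Let $(A,B)$ and $(A',B')$ be compatible outcomes for the messages $i$ and $j$. They come from pairs $(x_t,y_t)$ and $(x'_t,y'_t)$ that are compatible for every $t$. By Definition 4.1 and (4),
$$AB'^{\mathsf T}=I_d+\sum_{t=1}^T\langle x_t,y'_t\rangle\,v_tv_t^{\mathsf T}=I_d+\sum_{t=1}^TM_{ij}^{(t)}\,v_tv_t^{\mathsf T}=\delta_{ij}I_d .$$

Taking $i=j$ shows that every outcome with a nonzero projection is a vertex of $G_{k,d}(\mathbb F)$. For $i\ne j$ we obtain $AB'^{\mathsf T}=0$, and the symmetry of compatibility gives $A'B^{\mathsf T}=0$. The two outcomes are therefore adjacent in $G_{k,d}(\mathbb F)$. By Lemma 2.2, $\alpha^*(G)\ge2^m\ge2^{k/32-2}$. ∎

## 5 Discussion

Theorem 1.2 shows that any upper bound on $c^*(G)$ in terms of $c(G)$ must grow at least exponentially. We do not know whether such a bound exists at all. Minrank over $\mathbb F_2$ cannot certify a gap that is more than exponential, because the theorem of Chlamtáč and Haviv [8] and Theorem 1.1 give $c^*(G)\le2^{\mathrm{minrk}_2(G)/2}+1$. This limitation is not known to us for larger fields or for the block version of minrank.

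For $\overline{G_k}$ itself, Theorem 1.3 places $\log_2c^*$ between $\Omega(\sqrt k)$ and about $k/2$. The loss arises because Lemma 4.2 handles one cut at a time. One could try to work with a complete graph of measurements in place of a complete bipartite one. Its triangles, however, violate the link condition at the apex $o$, so a different complex would be needed.

Finally, our channels are explicit, but the entangled state is obtained through Theorem 2.8. A direct construction of finite quotients of $\Gamma_M$ in which $J$ survives would give a bound on the amount of entanglement that the exponential advantage requires.
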